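\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\newtheorem{disclaimer}[thm]{Disclaimer}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hooksymp}{\overset{s}\hookrightarrow}

\begin{document}

\title{Stabilized embeddings between four-dimensional ellipsoids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the smallest dilate of $E(1,b)\times\C$ into which $E(1,a)\times\C$ embeds symplectically, for all integers $a$ and $b$. For integral $b\geq 3$ our formula holds for all real $a$ outside a set of measure less than two. For every real $b>2$ not in $\Z+\frac12$ it holds on a set of density one. The embeddings come from inequalities between twist maps of a square, and the matching obstructions come from rational curves associated with Kronecker quivers.
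\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Context}

\subsubsection{Stabilized ellipsoid embeddings}
Put $E(a,b)=\{\pi|z_1|^2/a+\pi|z_2|^2/b\leq 1\}\subset\C^2$ and $\mu E(a,b)=E(\mu a,\mu b)$. McDuff \cite{M} gave a complete criterion for one such ellipsoid to embed symplectically into another. No analogue is known in higher dimensions. Since the work of Guth \cite{Gu} and Hind--Kerman \cite{HK}, the main test case has been the stabilized problem \cite[Question 1.4]{S}, which in dimension six reads as follows.

\begin{question}\label{q:main}
For $a,b\geq 1$, what is
\[
c_b(a):=\inf\{\mu\;:\;E(1,a)\times\C\hooksymp \mu E(1,b)\times\C\}\,?
\]
\end{question}

Note that $c_b(a)$ is nondecreasing in $a$ and $c_b(a)/a$ is nonincreasing, so $c_b$ is continuous. Siegel \cite{S} introduced higher symplectic capacities with this question in mind, and conjectured that they answer it completely. McDuff and Siegel \cite{MS1} later expressed such obstructions in terms of rational curves with one distinguished cusp. They conjecture that for closed targets these curves give sharp bounds \cite[(1.2.3)]{MS3}.

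\subsubsection{Earlier results}
The function $c_1$ was computed in \cite{MS2}, and the results there for $\CP^1\times\CP^1$, together with \cite{CHS}, also give $c_2$. In these two cases every value is attained either by a four-dimensional embedding times the identity or by Hind's folding construction \cite{H}. For larger $b$, Cristofaro-Gardiner, Hind and Siegel proved the following.

\begin{thm}[\cite{CHS}]\label{thm:CHS}
For $b\geq 2$ and $a\geq b-1$, folding gives $c_b(a)\leq \frac{2a}{a+b-1}$. Equality holds if $a>b$ are integers of opposite parity.
\end{thm}

They observed that folding is not always optimal for integers of the same parity, and left that case open. Apart from some small values of $a$, this theorem determines $c_b$ only on a discrete set.

\subsection{Positive Hamiltonians}
We first describe the construction informally. The ellipsoid $E(1,b)$ is the region under the graph of a Hamiltonian which rotates a disc of area one through $b$ turns. Call this rotation $\rho^b$, and write $g\preceq h$ if $hg^{-1}$ is generated by a nonnegative Hamiltonian. Suppose that $1\preceq\phi\preceq\rho^b$, and that $\phi$ fixes pointwise a disc of area $r$, with action $t$. Then $E(1,b)$ contains a copy of the solid torus $\{\pi|z_1|^2\leq r,\ \pi|z_2|^2=t\}$. An ellipsoid is swept out by such solid tori. If we can embed them in a smooth family, possibly overlapping one another, then the extra factor $\C$ can be used to separate them.

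So we need a path of maps $\phi$, together with a path of proofs that $1\preceq\phi\preceq\rho^b$. We model the disc on a square, and attach to each interval $I\subset[0,1]$ the full twist $R_I$ of the strip above it. This twist is generated, approximately, both by a linear function of the horizontal coordinate and by a linear function of the vertical one. The first description lets us compare twists, and the second lets us move them sideways at a known cost. The optimal embeddings result from using both.

The order goes back to Eliashberg--Polterovich \cite{EP}, and the use of regions under graphs to Lalonde--McDuff \cite{LM}. Moving a large map at a small cost is Sikorav's trick \cite{Sik}, and the two descriptions of $R_I$ come from Traynor's rectangular coordinates \cite{T}. The separation step is a form of the lift in symplectic folding \cite{Sch,H}.

\subsection{Main results}

\subsubsection{Integral ellipsoids}
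Our first result completes the solution of Question~\ref{q:main} for integers.

\begin{thm}\label{thm:integers}
Let $a\geq1$ and $b\geq 3$ be integers. Then
\[
c_b(a)=\begin{cases}
1 & \text{if } a\leq b,\\[4pt]
\dfrac{2a}{a+b-1} & \text{if } a>b \text{ and } a-b \text{ is odd},\\[10pt]
\dfrac{2(a-1)}{a+b-2} & \text{if } b<a\leq 3b-2 \text{ and } a-b \text{ is even},\\[10pt]
\dfrac{2a(a-4)}{a^2+(b-5)a-3b+2} & \text{if } a\geq 3b-2 \text{ and } a-b \text{ is even}.
\end{cases}
\]
\end{thm}

\begin{example}
The table compares some values of $c_4$ with the bounds which follow from Theorem~\ref{thm:CHS} by monotonicity and scaling.
\[
\begin{array}{|c|c|c|c|c|c|}\hline
a & 8&10&12&14&16\\ \hline
\text{lower bound} & 7/5&3/2&11/7&13/8&5/3\\ \hline
c_4(a) & 7/5&3/2&96/61&70/43&192/115\\ \hline
\text{folding} & 16/11&20/13&8/5&28/17&32/19\\ \hline
\end{array}
\]
Each $c_4(a)$ in the table is below both the folding bound and the four-dimensional volume bound $\sqrt{a/4}$. So neither of the earlier constructions is optimal here.
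\end{example}

\subsubsection{Real parameters}
Let $b>2$ with $b\notin\Z+\frac12$. Throughout the paper we write
\[
b=n+h,\quad n\in\Z,\quad |h|<\tfrac12,\qquad h_+=\max(h,0),\qquad B=n+2h_+ .
\]
Thus $B=b$ when $b$ is an integer. The letter $k$ always denotes an integer with $k\geq n+1$ and $k\equiv n+1\pmod 2$. Put
\[
S_k(a)=\frac{2\min(a,k)}{k+B-1},\qquad
D_k(a)=\frac{2a}{a+1+\frac{B-2}{k-3}\,(k-1-|a-k|)},
\]
where $D_k$ is used only for $k\geq4$. The formula we prove is
\begin{equation}\label{eq:formula}
c_b(a)=\max\big(S_k(a),D_k(a)\big).
\end{equation}

\begin{thm}\label{thm:integer_b}
Let $b\geq 3$ be an integer. Then \eqref{eq:formula} holds for all $a\in I_k$, where
\[
I_k=\begin{cases}
[1,\,b+2] & \text{if } k=b+1,\\[2pt]
[k-1+\frac1{k-5},\;k+1] & \text{if } b+3\leq k<3b-3,\\[2pt]
[k-1+\frac1{k-5},\;k+1+\frac1k] & \text{if } k\geq 3b-3.
\end{cases}
\]
The intervals $I_k$ contain every positive integer, and their complement in $[1,\infty)$ has measure less than $2$.
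\end{thm}

\begin{thm}\label{thm:real_b}
For each $b>2$ not in $\Z+\frac12$ there is a constant $C$ such that \eqref{eq:formula} holds whenever $a\geq C$ and $\operatorname{dist}(a,\Z)\geq C/a$. Here $k$ is the integer of the parity of $n+1$ closest to $a$. In particular \eqref{eq:formula} determines $c_b$ on a set of density one.
\end{thm}

For instance, if $n\geq3$ and $n-\frac12<b<n$, then $c_b=c_n$ on a set of density one, although $E(1,b)$ is strictly smaller than $E(1,n)$.

\begin{remark}
All of our lower bounds come from cuspidal rational curves in a Hirzebruch surface compactifying the target. So in the ranges above these curves are a complete set of obstructions, both for the ellipsoid and for that surface. They are obstructions of the kind which \cite[\S6.3]{S} expects the higher capacities to detect. We do not compute the capacities, and we do not assume the virtual techniques used to define them.
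\end{remark}

\begin{disclaimer}
We do not answer Question~\ref{q:main} in full. The gaps between the intervals $I_k$ remain open, as do the parameters omitted from Theorem~\ref{thm:real_b}. Our embeddings extend to $\C^N$ for all $N\geq1$ by taking products, but the obstruction theorem we quote is available for these targets only under a semipositivity hypothesis, which is automatic for $N=1$.
\end{disclaimer}

\subsection{Outline}
In \S\ref{sec:twists} we set up the order and prove the rules for twists. In \S\ref{sec:order_to_emb} we turn inequalities into stabilized embeddings, and in \S\ref{sec:construction} we find the inequalities we need. The obstructions are in \S\ref{sec:obstructions}, which is independent of \S\S\ref{sec:twists}--\ref{sec:construction}. The bounds are compared in \S\ref{sec:proofs}.

\section{Twists of the square}\label{sec:twists}

\subsection{A preorder on families}
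Let $Q=(0,1)^2$, with coordinates $(x,y)$ and area form $\omega=dy\wedge dx$. Our convention is $\iota_{X_H}\omega=dH$, so the flow of the function $y$ moves points to the left with unit speed. The flow of $H$ is written $\varphi^H_\theta$, and we say that $H$ \emph{generates} $\varphi^H_1$.

A \emph{family} $g$ is a sequence, indexed by $\nu\geq 1$, of smooth paths $u\mapsto g^\nu_u$, $u\in[0,1]$, of compactly supported Hamiltonian diffeomorphisms of $Q$. Families form a group. The index $\nu$ controls approximation errors, and $o(1)$ denotes a quantity tending to zero as $\nu\to\infty$, uniformly in all other variables. Discs, intervals and real parameters below may depend smoothly on $u$. We usually omit $u$ and $\nu$ from the notation.

\begin{definition}
We write $g\succeq 1$ if $g^\nu_u$ is generated by a Hamiltonian $G^\nu_u\geq -o(1)$ which, for each $\nu$, is smooth and compactly supported jointly in $u$, time and the point of $Q$. We write $g\preceq h$ if $hg^{-1}\succeq1$, and $g\approx h$ if $g\preceq h\preceq g$.
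\end{definition}

The families $g\succeq1$ are closed under products and conjugation. Hence $\preceq$ is transitive and invariant under left and right multiplication. If $G$ and $H$ generate $g$ and $h$, then $(H-G)\circ\varphi^G_\theta$ generates $g^{-1}h$. So
\begin{equation}\label{eq:pointwise}
G\leq H+o(1)\quad\Longrightarrow\quad g\preceq h .
\end{equation}

\subsection{Twists of discs}
A \emph{disc} is an open set $\Delta\subset Q$, of area $|\Delta|$, together with a symplectomorphism $z:\Delta\to\{\pi|z|^2<|\Delta|\}$. Its \emph{depth function} is $d=|\Delta|-\pi|z|^2$. The flow of $d$ has period one.

Let $f$ be a continuous function with $f(0)=0$, depending continuously on $u$. Choose smooth functions $f^\nu$ which vanish near $0$ and converge uniformly to $f$. We write $e(f(d))$ for the family generated by $f^\nu(d)$, extended by zero. By \eqref{eq:pointwise} it is independent of the $f^\nu$ up to $\approx$. For fixed $d$ it is monotone in $f$ and takes sums to products.

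The \emph{twist} of $\Delta$ is $R_\Delta=e(d)$. Taking $(f^\nu)'=1$ outside a very short interval, we may arrange that $R_\Delta$ is supported in as thin a collar of $\partial\Delta$ as we like. So $R_\Delta$ commutes, up to $\approx$, with any family compactly supported in $\Delta$.

\begin{lemma}\label{lem:nested}
If $\Delta\subset\Delta'$ and $|\Delta'|-|\Delta|=o(1)$, then $R_\Delta\approx R_{\Delta'}$.
\end{lemma}

\begin{proof}
The Hamiltonian of $R_\Delta$ is supported in a closed round subdisc of $\Delta$. The space of symplectic embeddings of a closed disc into an open disc is connected. By isotopy extension there is therefore a family $\psi$, compactly supported in $\Delta'$, which carries this subdisc to the concentric disc of the same area in $\Delta'$, respecting the coordinates. Then $\psi R_\Delta\psi^{-1}$ is generated by a function of $d'$ which differs from $d'$ by $o(1)$. Hence $R_\Delta\approx\psi^{-1}R_{\Delta'}\psi\approx R_{\Delta'}$.
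\end{proof}

\subsection{Twists of intervals}

\begin{lemma}\label{lem:depth}
There is a sequence of depth functions $d^\nu$ on $Q$ such that $d^\nu\leq y+o(1)$ everywhere and $d^\nu\to y$ in $C^1$ on compact sets.
\end{lemma}

\begin{proof}
Let $\eta=\eta_\nu\to0$. For $0<t\leq 1-2\eta$ take the boundary of the rectangle $[\eta t,1-\eta t]\times[t,1-\eta t]$, and round its corners on the scale $\eta^2t$. Continue these curves by a nested family which shrinks to a point and ends with round circles. Let $1-d^\nu$ be the area enclosed by the curve through a given point. This is a depth function by \cite[Lemma 3.1.5]{Sch}. On the curve with parameter $t$ we have $y\geq t$ and $d^\nu=t+O(\eta)$, with the same estimate for the $t$-derivative. Inside the last such curve $y\geq 1-2\eta$. Finally, for large $\nu$ a given compact set meets only the flat bottom sides of the curves, where $y=t$.
\end{proof}

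Let $I=[\alpha,\alpha']\subset[0,1]$ have positive length. Rotating the square and rescaling it horizontally, we obtain three sequences of depth functions on $I\times(0,1)$, with the end segments removed. They approximate
\[
x-\alpha,\qquad \alpha'-x,\qquad |I|\,y
\]
in the sense of Lemma~\ref{lem:depth}, and we call them the \emph{left}, \emph{right} and \emph{bottom} depths of $I$.

A sequence of discs \emph{fills} $I$ if their areas tend to $|I|$ and they lie in $\{\alpha-o(1)<x<\alpha'+o(1)\}$. Any two such sequences lie in a common sequence of rectangles filling $I$. By Lemma~\ref{lem:nested} their twists agree up to $\approx$, and we denote any of them by $R_I$. We put $R=R_{[0,1]}$.

Fix smooth nondecreasing functions $\chi=\chi^\nu$ with $\chi(v)=0$ for $v\leq 1/\nu$ and $\chi(v)=v-2/\nu$ for $v\geq3/\nu$. We use two more kinds of families.
\begin{itemize}
\item For $f$ on $[0,1]$ with $f(0)=0$, put $V(f)=e(f(d))$, where $d$ is the left depth of $[0,1]$.
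\item For a fixed interval $J$ with bottom depth $d$, let $\rho_J^s$ be the time $s$ map of $\chi(d)/|J|$. Put $\rho^s=\rho^s_{[0,1]}$.
\end{itemize}
Note that $\rho_J^s\succeq1$ for $s\geq0$, and that $\rho_J^{|J|}\approx R_J$.

\begin{prop}\label{prop:rules}
Let $m\geq1$ be an integer. Let $I'$ be obtained from $I=[\alpha,\alpha']$ by removing a segment of length $\delta\in[0,|I|)$ from its left (resp.\ right) end.
\begin{enumerate}
\item[(a)] $R_I^mR_{I'}^{-m}\approx e(m\min(d,\delta))\succeq1$, where $d$ is the left (resp.\ right) depth of $I$. Also $V((x-\alpha)_+)\approx R_{[\alpha,1]}$.
\item[(b)] $R_I^mR_{I'}^{-m}\preceq V(f)$ if $f\geq0$ everywhere and $f\geq m\delta$ on $I$. If the left end was removed, it suffices that $f\geq0$ everywhere and $f\geq m\min(x-\alpha,\delta)$ on $I$.
\item[(c)] If $I\subset J$, then $R_I$ and $R_J$ commute up to $\approx$, and $R_JR_I^{-1}\succeq\rho_J^{|J|-|I|}$.
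\item[(d)] If $I$ and $I-s$ lie in $J$, then $\rho_J^sR_I\rho_J^{-s}\approx R_{I-s}$.
\end{enumerate}
\end{prop}

\begin{proof}
For (a), the disc $\{d>\delta\}$ has area $|I'|$, and it fills $I'$ by the upper bound on $d$ in Lemma~\ref{lem:depth}. Its twist is $e((d-\delta)_+)$. Both statements follow.

For the other parts we use the following freedom. The twists $R_I$ are unchanged up to $\approx$ if their index $\nu$ is replaced by any $\nu_0(\nu)\to\infty$. If $\nu_0$ grows slowly enough, then any convergence which holds on compact sets as $\nu\to\infty$ holds up to $o(1)$ on the support of these slowed families.

For (b), the Hamiltonian of $V(f)$ is at least $-o(1)$ and converges to $f(x)$ on compact sets. The slowed Hamiltonian from (a) is at most $m\delta+o(1)$, and in the left case at most $m\min(x-\alpha,\delta)+o(1)$. Now apply \eqref{eq:pointwise}.

For (c), the commutation holds because $R_I$ is compactly supported in the rectangle over $J$. The Hamiltonian of $\rho_J^{|I|}$ is nonnegative and converges to $|I|y$ on compact subsets of that rectangle, while the bottom depth of $I$ is at most $|I|y+o(1)$. As in (b) we get $R_I\preceq\rho_J^{|I|}$, which is the claim.

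For (d), the flow $\rho_J^s$ converges to the translation by $-s$ on compact subsets of the rectangle over $I$. So it carries a slowly growing sequence of discs filling $I$ to one filling $I-s$, and it conjugates their twists.
\end{proof}

\section{From inequalities to embeddings}\label{sec:order_to_emb}

Let $\lambda$ be a primitive of $\omega$, and let $\phi$ be generated by a compactly supported Hamiltonian $F$. The \emph{action} of a fixed point of $\phi$ is the integral of $\lambda+F\,d\theta$ along its orbit. It is the value of the compactly supported primitive of $\phi^*\lambda-\lambda$, so it does not depend on $F$.

\begin{prop}\label{prop:embedding}
Let $\phi$ be a family with $1\preceq\phi\preceq\rho^b$. Let $(r(u),t(u))$ be a path with $r>0$, $t(0)=0$ and $t$ nondecreasing. Suppose that $\phi_u$ is the identity, with action $t(u)+o(1)$, on a disc $\Delta_u$ of area $r(u)+o(1)$. If $r_1,t_1>0$ satisfy
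\[
t(1)>t_1\qquad\text{and}\qquad \frac{r(u)}{r_1}+\frac{t(u)}{t_1}>1\ \text{ for all }u,
\]
then $E(r_1,t_1)\times\C\hooksymp\mu E(1,b)\times\C$ for every $\mu>1$.
\end{prop}

\begin{proof}
Choose $r_2>r_1$ and $t_2>t_1$ satisfying the same inequalities. Fix a small $\eta>0$ and then a large $\nu$.

\emph{Step 1: the domains.} Let $F_u$ and $U_u$ generate $\phi_u$ and $\rho^b\phi_u^{-1}$. After reparametrizing time, we may assume that they are supported in $\theta\in(0,\frac12)$ and $\theta\in(\frac12,1)$ respectively, and that both are at least $-\eta$. Put
\[
H_u=F_u+U_u+4\eta,\qquad H_*=b\chi(d)+4\eta,
\]
where $d$ is the bottom depth of $[0,1]$. All these Hamiltonians have time one map $\rho^b$, and they are at least $2\eta$. Use polar coordinates $\tau=\pi|z_2|^2$ and $\theta\in\R/\Z$ on $\C$, and let
\[
X_u=\{\tau<H_u(\theta,z)\},\qquad X_*=\{\tau<H_*(z)\}
\]
be the corresponding domains in $Q\times\C$. Identify $Q$ with a round disc using the coordinate which defines $d$. Then the closure of $X_*$ is a star-shaped subset of $(1+4\eta)E(1,b)\subset\C^2$.

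\emph{Step 2: identifying the domains.} For any Hamiltonian $H$, the map
\[
\Phi_H(z,\theta,\tau)=\big(\varphi^H_\theta(z),\ \theta,\ \tau+H(\theta,\varphi^H_\theta(z))\big)
\]
preserves $\omega+d\tau\wedge d\theta$. Since the time one maps agree, $\Sigma_u=\Phi_{H_u}\Phi_{H_*}^{-1}$ descends to $Q\times\R/\Z\times\R$. It takes the graph of $H_*$ to the graph of $H_u$, and it is the identity when $z$ is near $\partial Q$.

Extended by the identity, $\Sigma_0$ is a symplectomorphism from $\C^2\setminus\overline{X}_*$ to $\C^2\setminus\overline X_0$. We apply the Gromov--McDuff theorem \cite[Theorem 9.4.2]{MSal}. It says that a symplectic four-manifold without exceptional spheres, which outside a compact set $K$ is identified with the complement of a compact star-shaped set in $\C^2$, is symplectomorphic to $\C^2$ by a map agreeing with this identification outside any given neighborhood of $K$. Thus $X_0$ embeds in an arbitrarily small neighborhood of $\overline X_*$.

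The isotopy $\Sigma_u\Sigma_0^{-1}$ is Hamiltonian, because it is the identity near $\partial Q$. Multiply its Hamiltonian by a function of $\tau$ which vanishes for $\tau\leq\eta/2$ and equals one for $\tau\geq\eta$. The resulting isotopy extends across $\tau=0$ and carries $X_0$ to $X_u$. For small $\eta$ we obtain a smooth family of symplectic embeddings $X_u\hookrightarrow\mu E(1,b)$.

\emph{Step 3: the solid tori.} Let $\tilde t(u)$ be the action of $\phi_u$ on $\Delta_u$, and identify $\Delta_u$ with a round disc. Put
\[
\Psi_u(z,\theta,\tau)=\Phi_{F_u}\big(z,\theta,\tau-\tilde t(u)\big)
\qquad\text{for } z\in\Delta_u,\ \ |\tau-\tilde t(u)-2\eta|<\eta .
\]
This is well defined for $\theta\in\R/\Z$, since $\phi_u$ is the identity on $\Delta_u$. Its last coordinate lies between $F_u+\eta$ and $F_u+3\eta$, so it is a symplectic embedding into $X_u$. The integral of $\lambda+\tau\,d\theta$ over the loop $\theta\mapsto\Psi_u(z,\theta,\tau)$ is $\tilde t+(\tau-\tilde t)=\tau$, so $\Psi_u$ is exact. By Step 2 we may regard the $\Psi_u$ as exact embeddings into $\mu E(1,b)$.

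\emph{Step 4: separating the solid tori.} As $t$ is nondecreasing, there is a function $\sigma(u)$ with $\sigma'>0$ and $|\sigma-\tilde t-2\eta|<\eta/2$. We use $\sigma$ as the parameter. By exactness, the pullback under $\Psi_\sigma$ of the contraction of the symplectic form with $\partial_\sigma\Psi_\sigma$ equals $dK_\sigma$, for functions $K_\sigma$ depending smoothly on $\sigma$. Hence
\begin{equation}\label{eq:lift}
(w,\sigma,\xi)\longmapsto\big(\Psi_\sigma(w),\ \sigma,\ \xi-K_\sigma(w)\big)
\end{equation}
is a symplectic embedding of its domain into $\mu E(1,b)\times\R^2$, where $\R^2$ carries $d\sigma\wedge d\xi$. Now let
\[
W=\Big\{(z,\theta,\tau)\;:\;\tau\geq3\eta,\quad \frac{\pi|z|^2}{r_2}+\frac{\tau-3\eta}{t_2}\leq1\Big\}.
\]
The shear $(z,\theta,\tau,\sigma,\xi)\mapsto(z,\theta-\xi,\tau,\sigma+\tau,\xi)$ is symplectic. It takes $W\times\{|\sigma|<\eta/4\}$ into the part of $W\times\R^2$ where $|\sigma-\tau|<\eta/4$. For small $\eta$, the inequalities for $r_2$ and $t_2$ show that this part lies in the domain of \eqref{eq:lift}.

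The strip $\{|\sigma|<\eta/4\}$ is symplectomorphic to $\C$. The set $W$ contains the product of a two-torus with an open triangle with legs $r_2$ and $t_2$, and this contains a copy of $E(r_1,t_1)$ by Traynor's construction \cite{T}, \cite[\S3.1]{Sch}.
\end{proof}

\section{Construction of embeddings}\label{sec:construction}

\subsection{The general construction}
Fix an integer $m\geq1$ and put $k=n+2m-1$. Our maps depend on four parameters $\kappa,\eps,\zeta,s$. Put
\begin{align*}
\beta&=1-2\kappa-\eps, & \Lambda&=(n-1)\kappa+h_+-m\beta,\\
r&=1-\kappa-\eps-\zeta, & t&=\Lambda+(n+m)\eps+(k+2)\zeta .
\end{align*}

\begin{definition}
The parameters are \emph{admissible} if:
\begin{enumerate}
\item[(i)] $\kappa\geq|h|$, $\ \eps\geq0$, $\ \beta\geq0$, $\ 0\leq s\leq\kappa$ and $0\leq\zeta<\kappa$, with $\zeta>0$ allowed only when $\beta=0$ and $s=\kappa$;
\item[(ii)] $\Lambda\geq s+m\min(\eps,\kappa-s)$;
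\item[(iii)] if $s+\eps<\kappa$, then $(n-1)(s+\eps)+\min(s+\eps,h_+)\geq s+m\eps$.
\end{enumerate}
\end{definition}

Given admissible parameters, define functions on $[0,1]$ by
\begin{align*}
A(x)&=(x-h_+)_+-(x-\kappa)_+,\\
P(x)&=\min\big(m\beta,\ (m\beta-n(\kappa-x))_+\big),\\
N_v(x)&=m\min\big(\eps,(x-v)_+\big)\qquad(0\leq v\leq\kappa),\\
L_0(x)&=nx-A(x)-P(x)+N_\kappa(x),\\
L(x)&=L_0\big(\min(x,\kappa+\eps)\big).
\end{align*}
The function $P$ equals $m\beta$ on $[\kappa,1]$. It vanishes at $0$, because $\Lambda\geq0$ gives $m\beta\leq n\kappa$. Note that $L\leq L_0$ and $L(\kappa)=\Lambda$, and that $L$ equals $\Lambda+(n+m)\eps$ on $[\kappa+\eps,1]$.

\begin{lemma}\label{lem:pointwise}
For admissible parameters, $L(x)\geq\min(x,s)+N_s(x)$ on $[0,1]$.
\end{lemma}

\begin{proof}
Let $f$ be the difference of the two sides. Condition (ii) says that $f(\kappa)\geq0$. The function $f$ increases on $[\kappa,\kappa+\eps]$ and is constant afterwards. On the interval ending at $\kappa$ where $P$ has slope $n$, it is nonincreasing. So $f\geq0$ on all these intervals.

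On the rest of $[0,\kappa]$ we have $P=0$, and $f$ equals
\[
f_0(x)=(n-1)x+\min(x,h_+)-\min(x,s)-N_s(x).
\]
On $[0,s]$ we have $f_0\geq(n-2)x\geq0$. On $[s,\min(s+\eps,\kappa)]$ the function $f_0$ is concave. It is nonnegative at the right endpoint, by (iii) if $s+\eps<\kappa$ and because $f_0(\kappa)\geq f(\kappa)$ otherwise. Beyond $s+\eps$ it increases.
\end{proof}

\begin{prop}\label{prop:certificate}
For any smooth path of admissible parameters there is a family $\phi$ with $1\preceq\phi\preceq\rho^b$ which is the identity, with action $t+o(1)$, on a disc of area $r+o(1)$.
\end{prop}

\begin{proof}
For $0\leq v\leq\kappa$, let $X_v$ and $Y_v$ be the families generated by
\[
m\big(\chi(d)-\chi(d-\eps)\big)\qquad\text{and}\qquad(k+2)\big(\chi(d')-\chi(d'-\zeta)\big),
\]
where $d$ and $d'$ are the left depths of $[v,v+\kappa+\eps]$ and $[v+\eps,v+\kappa+\eps]$. Below, (a)--(d) refer to Proposition~\ref{prop:rules}. By (a),
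\[
X_v\approx R^m_{[v,\,v+\kappa+\eps]}R^{-m}_{[v+\eps,\,v+\kappa+\eps]},\qquad
Y_v\approx R^{k+2}_{[v+\eps,\,v+\kappa+\eps]}R^{-(k+2)}_{[v+\eps+\zeta,\,v+\kappa+\eps]} .
\]
So by (d), conjugation by $\rho^{w}$ lowers the subscript of $X_v$ or $Y_v$ by $w$. The same holds for $\rho_J^w$ as long as the intervals stay in $J$. Put $Z_v=X_vY_v$ and $\Theta=V(L)Y_\kappa$, and define
\[
\phi=\Theta Z_0^{-1}\ \text{ if }h\leq0,\qquad \phi=Z_0^{-1}\Theta\ \text{ if }h>0 .
\]

\emph{The fixed disc.} Let $\Delta$ be the rectangle $(1-r+\delta,1-\delta)\times(\delta,1-\delta)$, with $\delta=\delta_\nu\to0$ slowly. The Hamiltonians of $X_0$ and $Y_0$ are supported in $\{x<\kappa+\eps\}$, so they vanish on $\Delta$. Smoothing $L$ so that it stays constant on $[\kappa+\eps+\delta/2,1]$, we make the Hamiltonian of $V(L)$ constant on $\Delta$. The Hamiltonian of $Y_\kappa$ equals $(k+2)\zeta$ on $\Delta$. Indeed it vanishes identically if $\zeta=0$, while if $\zeta>0$ then $2\kappa+\eps=1$ and $d'>\zeta+3/\nu$ on $\Delta$. Hence $\phi$ is the identity on $\Delta$, with action $t+o(1)$.

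\emph{The lower inequality.} By (a) and (c) we have $V(\min(x,s))\approx RR_{[s,1]}^{-1}\succeq\rho^s$. By (b) we have $V(N_s)\succeq X_s$. So Lemma~\ref{lem:pointwise} gives
\[
\Theta\succeq\rho^sX_sY_\kappa\approx X_0Y_{\kappa-s}\,\rho^s\succeq X_0Y_{\kappa-s}.
\]
For each $u$, either $s=\kappa$, or $\zeta=0$ and every $Y_v$ is the identity. Thus the families $Y_{\kappa-s}$ and $Y_0$ are equal. We conclude that $\Theta\succeq Z_0$, that is, $\phi\succeq1$.

\emph{The upper inequality.} The main point is the following chain, which uses (a) twice and then (b):
\begin{align*}
V(N_\kappa)&\approx R^m_{[\kappa,1]}R^{-m}_{[\kappa+\eps,1]}
\preceq R^m_{[\kappa,1]}R^{-m}_{[\kappa+\eps,\,2\kappa+\eps]}\\
&\approx\big(R^m_{[\kappa,1]}R^{-m}_{[\kappa,\,2\kappa+\eps]}\big)X_\kappa\preceq V(P)X_\kappa .
\end{align*}
Since $L\leq L_0$, it follows that $\Theta\preceq V(nx-A)\,Z_\kappa$. Put $J=[h_+,1]$. Then $V(nx-A)\approx(R_JR_{[\kappa,1]}^{-1})^{-1}R^n$. By (c) this commutes with $Z_\kappa$ up to $\approx$, and it is at most $\rho_J^{-(\kappa-h_+)}R^n$. Therefore
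\[
\Theta\preceq Z_\kappa\,\rho_J^{-(\kappa-h_+)}R^n\approx\rho_J^{-(\kappa-h_+)}Z_{h_+}R^n .
\]
If $h\leq0$, the right side is $\approx\rho^{n-\kappa}Z_0$, and this is at most $\rho^bZ_0$ because $\kappa\geq-h$. If $h>0$, the right side is at most
\[
Z_hR^n\approx\rho^{-h}Z_0\,\rho^{h}\rho^n\preceq Z_0\,\rho^b .
\]
In both cases $\phi\preceq\rho^b$.
\end{proof}

\subsection{A path of parameters}
Put
\[
\kappa_0=\frac{m-h_+}{k},\qquad r_0=1-\kappa_0=\frac{k+B-1}{2k},\qquad T=\frac{k+B+1}2 .
\]
Direct substitution gives
\begin{equation}\label{eq:walls}
(k+2)r+t=T+\beta,\qquad\text{and}\qquad kr+t=kr_0+\eps\ \text{ when }\zeta=0 .
\end{equation}
Call a pair $(\kappa,\eps)$ a \emph{corner} if
\[
\kappa\geq\eps\geq0,\qquad\beta\geq0,\qquad\Lambda=\kappa+(m-1)\eps .
\]

\begin{thm}\label{thm:upper}
Let $(\kappa_*,\eps_*)$ be a corner, and let $(r_*,t_*)$ be the corresponding value of $(r,t)$ with $\zeta=0$. Let $\varrho>0$ satisfy $|h|\leq\varrho\leq\min(\kappa_0,\kappa_*)$. Then for $k\leq a\leq k+2$,
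\[
c_b(a)\leq\frac{a}{\min\big(ar_0,\ ar_*+t_*,\ T-(k+2-a)\varrho\big)} .
\]
\end{thm}

\begin{proof}
We follow four line segments, parametrized smoothly by stopping at their endpoints. On the first three $\zeta=0$. Condition (i) is clear on each of them.

\emph{First}, move $(\kappa,\eps,s)$ from $(\kappa_0,0,0)$ to $(\kappa_*,\eps_*,\kappa_*-\eps_*)$, with affine parameter $w\in[0,1]$. We have $\Lambda=s+m\eps$ at both ends, and hence throughout. This gives (ii). Since $s+\eps=w\kappa_*$ and $h_+\leq\kappa_*$, the left side of (iii) is at least $w((n-1)\kappa_*+h_+)\geq w\Lambda_*=s+m\eps$, where $\Lambda_*$ is the value of $\Lambda$ at the corner.

\emph{Second}, increase $s$ from $\kappa_*-\eps_*$ to $\kappa_*$. Here (iii) is vacuous. The right side of (ii) is $\kappa+(m-1)(\kappa-s)\leq\Lambda$.

\emph{Third}, keeping $s=\kappa$, move $(\kappa,\eps)$ to $(\varrho,1-2\varrho)$. Now (iii) is vacuous and (ii) reads $\Lambda\geq\kappa$. This is an affine condition which holds at both ends.

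\emph{Fourth}, increase $\zeta$ from $0$ to nearly $\varrho$. This is allowed since $\beta=0$ and $s=\kappa$.

The point $(r,t)$ traces the broken line through
\[
(r_0,0),\qquad(r_*,t_*),\qquad(\varrho,\,T-(k+2)\varrho),
\]
and ends as near to $(0,T)$ as we like. The coordinate $t$ is nondecreasing. On the third segment this is because \eqref{eq:walls} gives $t_*=T-(k+2)\kappa_*-(k+1)\beta_*\leq T-(k+2)\varrho$.

Let $t_1>0$ be less than the minimum in the statement, and put $r_1=t_1/a$. Then $ar+t>t_1$ at every vertex, and hence along the whole path. Propositions~\ref{prop:certificate} and~\ref{prop:embedding} give $c_b(a)\leq a/t_1$.
\end{proof}

\section{Obstructions}\label{sec:obstructions}

\subsection{Cuspidal curves}
Let $p\geq q\geq1$ be coprime. A \emph{$(p,q)$-sesquicurve} in a closed symplectic four-manifold is a rational symplectic curve with first Chern number $p+q$ and a cusp modeled on $\{z_1^p=z_2^q\}$. It may have other singularities, modeled on those of complex curves. For $q=1$ the cusp is a smooth point.

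\begin{thm}[{McDuff--Siegel \cite{MS1,MS2}; see \cite[(1.2.1), \S2.1, Proposition 2.2.6]{MS3}}]\label{thm:MS}
Suppose $M$ contains a $(p,q)$-sesquicurve of area $\mathcal A$. If $\mu^{-1}E(1,p/q)\times\C\hooksymp M\times\C$, then $\mu\geq p/\mathcal A$. An algebraic curve with these properties gives a sesquicurve for any K\"ahler form. The existence of a $(p,q)$-sesquicurve in a given homology class is invariant under deformation of the symplectic form.
\end{thm}

As in \cite{MS2}, our curves ultimately come from the tropical vertex. Here we also need to know their homology classes, so we write them down explicitly.

\begin{lemma}\label{lem:kronecker}
Let $\ell\geq3$, and let $d_1,d_2\geq1$ be coprime with $d_1^2+d_2^2<\ell d_1d_2$. Then there are polynomials $G,K\in\C[\tau]$ of degrees $d_1,d_2$ such that $G$ divides $K^\ell-1$ and $K$ divides $G^\ell-1$.
\end{lemma}

\begin{proof}
Compactify $\C^2$ to the weighted projective plane with weights $(d_1,d_2,1)$, and remove the three torus fixed points. Blow up $\ell$ distinct points on each coordinate axis. Consider the genus zero relative Gromov--Witten invariants for classes which meet the divisor at infinity once and have intersection zero with the proper transforms of the axes. These invariants do not depend on the blown up points \cite[Proposition 4.2]{GPS}, so we take the $\ell$th roots of unity on each axis.

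By theorems of Gross--Pandharipande--Siebert \cite{GPS} and Reineke \cite{R}, stated as Theorems 2 and 1 of \cite{GP}, the sum of these invariants is $\ell$ times the Euler characteristic of the moduli space of stable representations of the $\ell$-Kronecker quiver with dimension vector $(d_1,d_2)$. This space is smooth and projective. It is nonempty under our inequality \cite{Kac}, and it has no odd cohomology \cite{KW}. So some invariant is nonzero, and there is a stable map in one of these classes.

The axes are not complete, so they are not components of its image. Hence every component is disjoint from their proper transforms, and in particular none is exceptional. Every other complete curve meets the divisor at infinity, so there is just one component. Its affine part is parametrized by polynomials $(G,K)$ of degrees $(d_1,d_2)$. Disjointness from the proper transforms of the axes gives the two divisibilities.
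\end{proof}

\subsection{Lower bounds}

\begin{prop}\label{prop:lower}
We have $c_b(a)\geq S_k(a)$ for all $a$. If $k\geq6$, we also have
\[
c_b(a)\geq D_k(a)\qquad\text{for }\ k-1+\tfrac1{k-5}\leq a\leq k+1+\tfrac1k .
\]
\end{prop}

\begin{proof}
For $\delta>0$ let $M$ be the toric Hirzebruch surface with moment polygon $0\leq w_1\leq1$, $0\leq w_2\leq n(1-w_1)+h_++\delta$. It contains $\mu^{-1}E(1,b)$ for all $\mu>1$. We compute areas in the limit $\delta\to0$. The fiber class $F$ has area $1$, and the section class $\Gamma$ with $\Gamma^2=k-1$ has area $(k-1+B)/2$. Hirzebruch surfaces of the same parity are deformation equivalent as ruled surfaces. So by Theorem~\ref{thm:MS} we may construct our curves in any of them.

A smooth section in the class $\Gamma$ is a $(k,1)$-sesquicurve, so $c_b(k)\geq S_k(k)$. Monotonicity and scaling give $c_b\geq S_k$ everywhere.

Now put $\ell=k-3\geq3$. Take $G,K$ as in Lemma~\ref{lem:kronecker}, with $d_2-d_1$ prime to $\ell$ and $2d_2\neq(\ell+2)d_1$. Put
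\[
K'=\frac{1-G^\ell}{K},\qquad N=K+G^2K',\qquad z=\frac GN,\qquad v=GK' .
\]
The polynomials $G$ and $N$ are coprime, and $v$ is a polynomial of degree $d=(\ell+1)d_1-d_2$. Since $v(1/z-v)=KK'$, the curve $\tau\mapsto(z,v)$ in $\CP^1\times\CP^1$ satisfies
\begin{equation}\label{eq:curve}
z-v+zv^2=zG^\ell=z^{\ell+1}N^\ell .
\end{equation}

\emph{The surface.} Let $v_1(z)$ be the germ solving $z-v+zv^2=z^{\ell+1}$ with $v_1(0)=0$. At a zero of $G$ we have $z=v=0$ and $N^\ell=1+O(z)$. So \eqref{eq:curve} gives $v=v_1(z)+O(z^{k-1})$ there. Replace the fiber coordinate near $z=0$ by
\[
v'=\frac{v-v_1(z)}{z^{k-1}} .
\]
This amounts to $k-1$ elementary transformations, and it gives a Hirzebruch surface in which $\Gamma=\{v=\infty\}$ has self-intersection $k-1$. Let $C$ be the transformed curve. At the zeros of $G$ the coordinate $v'$ is finite, so $C$ meets $\Gamma$ only at $\tau=\infty$. If $q$ is the order of $z$ at $\tau=\infty$, then
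\[
C\cdot F=q+d_1,\qquad C\cdot\Gamma=d+(k-1)q .
\]

\emph{The cusp.} There are two cases.

If $2d_2>(\ell+2)d_1$, then $\deg N=d_2$, so $q=d_2-d_1>d$ and $d+q=\ell d_1$. The local coordinates $z$ and $1/v'$ vanish at $\tau=\infty$ to the orders $q$ and $p:=d+(k-1)q$.

If $2d_2<(\ell+2)d_1$, then $\deg N=d+d_1$ and $q=d$. With $w=1/v$, equation \eqref{eq:curve} becomes $z(1+w^2)-w=zw^2G^\ell$. So $w$ differs from a holomorphic function of $z$ by a term of order $3d-\ell d_1>d$. Therefore $1/v'=z^{k-1}w/(1-wv_1)$ differs from a holomorphic function of $z$ by a term of order $p:=(k+2)d-\ell d_1$.

In both cases $p$ and $q$ are coprime, by our assumptions on $d_1$ and $d_2$. Thus the parametrization is birational and $C$ has a $(p,q)$ cusp. In both cases $C\cdot\Gamma=\min(p,kq)$. The first Chern class is dual to $2\Gamma-\ell F$, and substitution gives $c_1(C)=p+q$. So $C$ is a $(p,q)$-sesquicurve.

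\emph{The area.} With $\lambda=(B-2)/(k-3)$, the symplectic class of $M$ is dual to $\frac{1-\lambda}2(2\Gamma-\ell F)+\lambda\Gamma$, as one checks on $F$ and $\Gamma$. Hence $C$ has area
\[
\tfrac{1-\lambda}{2}(p+q)+\lambda\min(p,kq)=p/D_k(p/q),
\]
and $c_b(p/q)\geq D_k(p/q)$.

\emph{The slopes.} In terms of $\gamma=d_2/d_1$, the two cases give
\[
\frac pq=k-1+\frac{\ell+1-\gamma}{\gamma-1}\qquad\text{and}\qquad\frac pq=k+2-\frac{\ell}{\ell+1-\gamma}.
\]
Together these define a continuous decreasing function of $\gamma$, which maps $[\frac2{\ell+2},\,\ell-\frac1{\ell-1}]$ onto the interval in the statement. For $\ell\geq3$ both endpoints satisfy $\gamma^2+1<\ell\gamma$. The allowed ratios $d_2/d_1$ are dense there: take $d_1$ to be a large prime and $d_2\equiv d_1+1\pmod\ell$ not divisible by $d_1$. The claim follows by continuity of $c_b$.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

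We apply Theorem~\ref{thm:upper} at three corners. Let $k\leq a\leq k+2$, and note that $ar_0=a/S_k(a)$ and $T=a/S_{k+2}(a)$.

\begin{enumerate}
\item[(1)] The corner with $\eps=0$ has $\beta=\frac{B-2}{k-1}$ and $\kappa=\frac{1-\beta}2$. Here $(r_*,t_*)=(\kappa+\beta,\kappa)$, so
\[
ar_*+t_*=a/D_{k+2}(a).
\]
This is at most $ar_0$, since $kr_*+t_*=kr_0$ and $r_*\leq r_0$.

\item[(2)] If $k\geq3B-3$ there is a corner with $\beta=0$, namely $\eps=\frac{B-2}{k-3}\leq\frac13$ and $\kappa=\frac{1-\eps}2$. Here $(r_*,t_*)=(\kappa,\kappa+k\eps)$, so
\[
ar_*+t_*=a/D_k(a).
\]
By \eqref{eq:walls} this equals $T-(k+2-a)\kappa$, which is at most $T-(k+2-a)\varrho$.

\item[(3)] If $b$ is an integer and $k\leq3b-3$, then $\kappa=\eps=\kappa_0$ is a corner. By \eqref{eq:walls} it satisfies $(k+1)r_*+t_*=T-\kappa_0=(k+1)r_0$. So for $a\leq k+1$ we have $ar_*+t_*\geq ar_0$ and $T\geq ar_0$.
\end{enumerate}

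\begin{proof}[Proof of Theorem~\ref{thm:integer_b}]
Since $h=0$, we may let $\varrho\to0$. For $k\leq a\leq k+2$, Theorem~\ref{thm:upper} and (1)--(3) give
\begin{align*}
c_b(a)&\leq\max\big(S_{k+2}(a),D_{k+2}(a)\big),\\
c_b(a)&\leq\max\big(S_k(a),D_k(a)\big)&&\text{if }k\geq3b-3,\\
c_b(a)&\leq S_k(a)&&\text{if }k\leq3b-3\text{ and }a\leq k+1 .
\end{align*}
For $k\geq b+3$ these give the upper bound in \eqref{eq:formula} on all of $I_k$, where for $a\leq k$ we use the first line with $k-2$ in place of $k$. The lower bound is Proposition~\ref{prop:lower}.

It remains to treat $k=b+1$. For $a\leq b+1$ the right side of \eqref{eq:formula} is $\max(a/b,1)$. This is an upper bound by inclusion, and a lower bound by Proposition~\ref{prop:lower} and Gromov's nonsqueezing theorem \cite{Gr}. For $b+1\leq a\leq b+2$ we have $D_k(a)=\frac a{b+1}<\frac{b+1}b=S_k(a)$, and we have shown that $c_b(a)=S_k(a)$.

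Finally, the gap after $I_k$ has length $\frac1{k-3}\leq\frac1{b-2}$ for each of the $b-2$ values $k<3b-3$. For $k\geq3b-3\geq6$ it has length less than $\frac1{k-3}-\frac1{k+1}$. The total is less than $1+\frac13+\frac15$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:integers}]
The case $a\leq b$ lies in $I_{b+1}$. Otherwise $a=k$ or $a=k+1$ for some $k$, and $a\in I_k$. In the first case $S_k(k)\geq D_k(k)$, which gives the second line of the formula. In the second case $S_k(a)$ and $D_k(a)$ are the expressions in the third and fourth lines, and $S_k(a)\geq D_k(a)$ exactly when $a\leq3b-2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:real_b}]
Put $\varrho=\max(|h|,\frac14)<\frac12$. As $k\to\infty$, the number $\kappa_0$ and the values of $\kappa$ at the corners (1) and (2) tend to $\frac12$. So Theorem~\ref{thm:upper} applies to both corners when $k$ is large.

Corner (2) gives $c_b\leq\max(S_k,D_k)$ on $[k,k+1]$. At corner (1) we have $r_*\geq\frac12$, and \eqref{eq:walls} gives $ar_*+t_*=T+\beta-(k+2-a)r_*$. This is at most $T-(k+2-a)\varrho$ as soon as
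\[
(k+2-a)\big(\tfrac12-\varrho\big)\geq\frac{B-2}{k-1},
\]
and then $c_b(a)\leq D_{k+2}(a)$. For large $C$, this condition holds on $[k+1,k+2]$ whenever $a\geq C$ and $\operatorname{dist}(a,\Z)\geq C/a$. For large $C$, every such $a$ also lies in the interval of Proposition~\ref{prop:lower} for the nearest $k$, which supplies the matching lower bound.
\end{proof}

\end{document}
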